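# Absence of ground-state condensation in one-dimensional Bose gases with finite compressibility

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the ground state of a one-dimensional Bose gas shows no Bose–Einstein condensation at any density where the thermodynamic compressibility is finite. This covers almost every chemical potential. The repulsion is a contact interaction plus a bounded potential of finite range, and neither integrability nor weak coupling is assumed. We cut the line into cells and treat all couplings between cells as quadratic forms controlled by a trace inequality. For such chains we establish an almost linear light cone at low energies. We then show that this cone is incompatible with long-range order when the compressibility is finite. The same argument gives a zero-temperature Mermin–Wagner theorem for quantum spin chains of finite range.

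## 1 Introduction

In 1964 Lenard proved that impenetrable bosons on a circle do not condense in their ground state [Len64]. Soon afterwards Mermin and Wagner [MW66] and Hohenberg [Hoh67] found a general mechanism that prevents the breaking of continuous symmetries in low dimensions. Their argument requires a positive temperature. At zero temperature Coleman excluded Goldstone bosons in relativistic theories with one space dimension [Col73], and Haldane's harmonic-fluid theory predicts that repulsive Bose gases on the line do not condense [Hal81].

The standard non-relativistic argument is due to Pitaevskii and Stringari [PS91]; see [Sha92, Mom96] for spin chains. It needs a bound on the static response at small, non-zero wave numbers. Reflection positivity provides such bounds in special lattice models, but the equation of state only controls the response at wave number zero. Some hypothesis is needed in general, as the Heisenberg ferromagnet and the critical examples in [WKL24] show.

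In the continuum, results that avoid this assumption rely on exact solutions. For a pure contact interaction the predicted correlations were derived from the Bethe ansatz under convergence hypotheses [Koz15]. For general potentials the size of the zero-momentum occupation is listed as an open problem in [ARS22], even in the dilute limit. We know of no proof that it is $o(N)$ for a non-integrable gas of penetrable bosons.

Our main result, Theorem 5.3, excludes condensation, including generalised condensation, assuming only that the thermodynamic compressibility is finite. By concavity this assumption holds for almost every chemical potential, whatever the interaction. Theorem 5.1 is the corresponding statement for general quantum chains.

The approach starts from the treatment of singular two-particle interactions on graphs by Bolte and Kerner [BK13]. They define the interaction as a boundary term in a closed quadratic form, control it by a trace inequality with a free length parameter, and obtain spectral information by bracketing with decoupled forms. None of these steps requires knowledge of the operator domain. We apply this scheme to artificial vertices inserted into the line, and let the length parameter depend on the particle number. This allows us to switch the couplings across many vertices on and off independently.

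From this we derive a bound of Lieb–Robinson type [LR72]. Such bounds are known for lattice bosons [KS21, YL22] and for continuum fermions with an ultraviolet regularisation [GNRS20]. They do not apply to our gas, in which particles can be arbitrarily fast. Using a Lieb–Robinson bound as a substitute for relativistic causality is familiar from Goldstone's theorem [Wre87].

Section 2 introduces the gas and a class of chains defined by quadratic forms. Section 3 shows that the gas belongs to this class. The light cone is constructed in Section 4, and long-range order is excluded in Section 5. A technical decoupling theorem is proved in the appendix.

## 2 Preliminaries

Positive constants are denoted by $c$ and $C$ and may change from line to line. They never depend on the size of the system.

### 2.1 The Bose gas

Let $g\ge0$, and let $u\ge0$ be an even, bounded, measurable function of compact support. We choose the unit of length so that $u$ vanishes outside $[-1,1]$. We assume that $g>0$, or that $u$ is bounded below by a positive constant near zero.

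On an interval or a circle the Hamiltonian of $N$ bosons is defined by the closed form $Q=T+gV+W$ on symmetric $H^1$-functions, where
$$
T[\psi]=\sum_i\int|\partial_i\psi|^2,\qquad V[\psi]=\sum_{i<k}\int_{x_i=x_k}|\psi|^2,\qquad W[\psi]=\sum_{i<k}\int u(x_i-x_k)|\psi|^2 .
$$
We use the same letters for the forms on Fock space.

On a circle of length $L$ the ground state is unique, positive and translation invariant. The eigenvalues of its one-particle density matrix are the occupation numbers $\mathcal N(p)$, $p\in2\pi\mathbb Z/L$, and the largest is $\mathcal N(0)$.

By the usual subadditivity argument [Rue69], the ground-state energy per length converges to a convex function $e(\rho)$ as $L\to\infty$ with $N/L\to\rho$. We put
$$
f(\mu)=\inf_{\rho\ge0}\bigl(e(\rho)-\mu\rho\bigr).
$$

**Definition 2.1.** A point $\mu$ is *regular* for a concave function $f$ if
$$
\liminf_{\delta\to0+}\ \delta^{-2}\bigl(2f(\mu)-f(\mu+\delta)-f(\mu-\delta)\bigr)<\infty .
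$$
The gas has *finite compressibility* at $\rho$ if $f(\mu)=e(\rho)-\mu\rho$ for some regular $\mu$.

Almost every $\mu$ is regular, since concave functions are twice differentiable almost everywhere. The compressibility is finite, in particular, if $e''(\rho)>0$ or if $e$ has a corner at $\rho$.

We shall use localisation in Fock space [Lew11]. Let $0\le\zeta\le1$, with $\zeta$ and $\sqrt{1-\zeta^2}$ smooth. Given a state $\Gamma$, apply the second quantisation of $\psi\mapsto\zeta\psi\oplus\sqrt{1-\zeta^2}\,\psi$ and trace out the second factor. The resulting state $\Gamma_\zeta$ has reduced density matrices $\zeta^{\otimes k}\gamma^{(k)}\zeta^{\otimes k}$. Its kinetic energy is controlled by
$$
|(\zeta\psi)'|^2\le|\psi'|^2+C|\psi|^2, \tag{2.1}
$$
where the last term is only needed where $\zeta$ is not locally constant.

### 2.2 Quantum chains defined by quadratic forms

At each site $j=1,\dots,\ell$ we are given a Hilbert space with three self-adjoint operators:

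- $h_j\ge1$, with compact resolvent;
- $N_j$, with spectrum in $\mathbb N_0$, commuting with $h_j$;
- a bounded operator $X_j$.

The sites $j$ and $j+1$ are coupled by a symmetric form $w_j$. For an interval $I$ of sites we set
$$
H_I=\sum_{j\in I}(h_j-\mu N_j-bX_j)+\sum_{j,\,j+1\in I}w_j \tag{2.2}
$$
on the form domain of $\sum_{j\in I}h_j$.

**Definition 2.2.** The chain is *admissible* if the following conditions hold.

**(A1)** One has $N_j^2\le Ch_j$ and $|\mu|+\|bX_j\|\le C$. Both $X_j$ and $w_j$ change each $N_k$ by at most $C$.

**(A2)** One has $\pm w_j\le C(h_j+h_{j+1})$ and, for all $0<\varepsilon\le1$,
$$
\pm w_j\le\varepsilon(h_j+h_{j+1})+C\varepsilon^{-1}(1+N_j+N_{j+1})^3 .
$$

**(A3)** Each $H_I$ has a finite infimum $E_I$, and $K_I:=H_I-E_I$ satisfies $h_j\le C(K_I+1)$ for all $j\in I$.

The forms $H_I$ are then closed, and the associated operators have compact resolvent. For the whole chain we write $K$, and $P_E$ denotes its spectral projection onto $[0,E]$.

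**Lemma 2.3.** *For adjacent intervals, $|E_{I\cup I'}-E_I-E_{I'}|\le C$. For intervals $J\subset I$, one has $K_J\le C(K_I+1)$.*

*Proof.* By (A2) and (A3), the coupling $w=H_{I\cup I'}-H_I-H_{I'}$ is bounded both by $C(K_I+K_{I'}+1)$ and by $C(K_{I\cup I'}+1)$. Testing with ground states of the decoupled and of the coupled form gives the first claim. It follows that $K_I+K_{I'}\le C(K_{I\cup I'}+1)$. Applying this twice gives the second claim. ∎

## 3 The Bose gas as a quantum chain

### 3.1 Contact interactions on an interval

For an interval $B$ of length $d$, a point $x\in B$ and $F\in H^1(B)$ one has
$$
|F(x)|^2\le\frac2d\|F\|^2+d\|F'\|^2,\qquad \frac1d\|F\|^2\le2|F(x)|^2+2d\|F'\|^2 . \tag{3.1}
$$
The first is the trace inequality [Kuc04, Lemma 8] on which [BK13] rests. The second follows from the fundamental theorem of calculus.

Apply the first inequality in the variable $x_i$, at the point $x=x_k$, with $d=\varepsilon/N$. On intervals of length at least one this gives
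$$
V\le\varepsilon T+C\varepsilon^{-1}N^3 . \tag{3.2}
$$

**Lemma 3.1.** *On an interval of length between $1$ and $12$ one has $N^2\le C(1+Q)$. If there are two species of particles, and $V_{ab}$ is the contact form between species $a$ and $b$, then*
$$
V_{12}\le C\,(V_{11}+V_{22}+T+N^2). \tag{3.3}
$$

*Proof.* Fix $N\ge2$ and divide the interval into $\lfloor N/2\rfloor$ equal boxes $B$. Let $n_{a,B}$ count the particles of species $a$ in $B$. Summing (3.1) over pairs gives
$$
V_{12}\le CN\sum_Bn_{1,B}n_{2,B}+CT,\qquad N\sum_Bn_{a,B}(n_{a,B}-1)\le C(V_{aa}+T).
$$
Together with $2n_1n_2\le n_1^2+n_2^2$ this yields (3.3).

For one species, $\sum_Bn_B(n_B-1)\ge N$, so that $N^2\le C(V+T)$. This proves the first claim if $g>0$. If $g=0$, use a fixed number of boxes so small that $u\ge c$ within each. Then $W\ge cN^2-CN$. ∎

### 3.2 Cutting the line

We place vertices at the points $10j$. Near the vertex $0$ a function $\psi$ is described by the pair $(\psi(x),\psi(-x))$, $0<x<1$. Continuity at the vertex couples the two components through the form domain. We remove this coupling by the rotation of Coifman and Meyer [CM91].

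Let $\vartheta$ be real and smooth, with $\vartheta(x)^2+\vartheta(-x)^2=1$ and $\vartheta(x)=1$ for $x\ge1$. Put
$$
\psi_1(x)=\vartheta(x)\psi(x)+\vartheta(-x)\psi(-x),\qquad \psi_2(x)=\vartheta(-x)\psi(x)-\vartheta(x)\psi(-x).
$$
The vertex condition becomes $\psi_2(0)=0$, with no condition on $\psi_1$. The kinetic energy density becomes $|\psi_1'|^2+|\psi_2'|^2$, plus terms with bounded coefficients and at most one derivative.

The map $\psi\mapsto\vartheta\psi_1$, with $\psi_1$ defined by the same formula on all of $\mathbb R$, is an orthogonal projection in $L^2(\mathbb R)$. Let $\Pi_j$ be its translate to $10j$. The projections $p_j=\Pi_j-\Pi_{j+1}$ are mutually orthogonal. The range $\mathfrak h_j$ of $p_j$ consists of functions supported in $D_j=[10j-1,10j+11]$, and
$$
\|p_j\psi\|_{H^1}\le C\|\psi\|_{H^1(D_j)}. \tag{3.4}
$$

The Fock space over $\bigoplus_{j\in I}\mathfrak h_j$ is the tensor product of the Fock spaces over the $\mathfrak h_j$. On the $j$-th factor let $N_j$ be the particle number, and let $h_j$ be given by the form $1+Q$.

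Since $D_j$ and $D_{j+2}$ are at distance $8$, every matrix element of $Q$ involves at most two adjacent cells. The restriction of $Q$ to the tensor product is therefore $\sum(h_j-1)+\sum w_j$. Here $w_j$ conserves $N_j+N_{j+1}$ and changes $N_j$ by at most two.

**Theorem 3.2.** *Let $X_j$ be translates of a bounded self-adjoint operator that changes the particle number by at most one. Then the chain (2.2) is admissible, with constants that are locally uniform in $(\mu,b)$.*

*Proof.* Lemma 3.1 gives (A1), and with it the compactness of $h_j^{-1}$. The kinetic part of $w_j$ contains at most one derivative. Together with (3.2) and $W\le CN^2$ this gives the second bound in (A2).

For the first bound in (A2), only the contact interaction within distance one of the vertex needs attention. There we regard the two components as two species. The sum $V_{11}+V_{12}+V_{22}$ is invariant under rotations of the components. Before the rotation, the physical contact form is $V_{11}+V_{22}$. After the rotation, the two diagonal forms occur in $h_j$ and $h_{j+1}$ with the weight $g(\vartheta(x)^4+\vartheta(-x)^4)\ge g/2$. Hence (3.3), applied after the rotation, gives the bound.

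It remains to prove (A3). Lemma 3.1 shows that $H_I$ is bounded below. Let $\Gamma$ be a state of finite energy. Denote by $q_j$ the expectation of $1+Q$, where only particles and pairs in $D_j$ are counted. The number of particles in $D_j$ has second moment at most $Cq_j$. By (3.4), and by (3.3) applied before the rotation, we also have $\langle h_j\rangle\le Cq_j$.

Localise with a function $\zeta$ that vanishes on $D_j$ and equals one outside $[10j-3,10j+13]$. It is constant within distance one of every vertex, so it commutes with all $p_k$. Thus $\Gamma_\zeta$ is again a state of the chain, and it agrees with $\Gamma$ on the sites with $|k-j|\ge2$. Positivity of the interaction and (2.1) give
$$
E_I\le\langle H_I\rangle_{\Gamma_\zeta}\le\langle H_I\rangle_\Gamma-q_j+C\max_{k\in I}q_k^{1/2}.
$$
Choosing $j$ with maximal $q_j$ yields $\max_kq_k\le C(\langle K_I\rangle_\Gamma+1)$. ∎

## 4 Propagation at low energies

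In this section the chain is any admissible one. Accuracy is measured by a large integer $n$, and $A\approx B$ means $\|A-B\|\le Ce^{-cn}$. Such errors may be multiplied by powers of $n$ or of $e^{\sqrt n}$.

For an interval $J$, an operator *outside* $J$ is a contraction acting on the other sites and on an auxiliary space $\mathbb C^d$. All estimates are uniform in $d$. A *form on* $J$ of *size* $\|z\|$ is a form
$$
Z=(K_J+1)^{1/2}z(K_J+1)^{1/2},
$$
where $z$ is bounded, self-adjoint and acts on $J$. Lemma 2.3 gives $\pm Z\le C\|z\|(K+1)$.

Fix an even function $0\le\chi\le1$ that equals one on $[-1,1]$, vanishes outside $(-2,2)$, and satisfies $|\chi^{(k)}|\le(Ck^2)^k$. Then $\chi(\omega)=\int\check\chi(t)e^{it\omega}dt$ with $|\check\chi(t)|\le Ce^{-c\sqrt{|t|}}$. As in [Has06] we filter in energy,
$$
Z_\eta=\int\check\chi(t)\,e^{itK/\eta}Ze^{-itK/\eta}\,dt .
$$
This multiplies the matrix element of $Z$ between energies $E$ and $E'$ by $\chi((E-E')/\eta)$. Hence $Z_\eta$ maps $\operatorname{ran}P_E$ into $\operatorname{ran}P_{E+2\eta}$, and
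$$
\|Z_\eta P_E\|\le C\|P_{E+2\eta}ZP_E\|\le C\|z\|(1+E+\eta). \tag{4.1}
$$

### 4.1 Local representatives

We first show that a filtered form which almost commutes with all operators outside $J$ acts, at low energies, like a bounded operator on $J$.

**Lemma 4.1.** *Let $Y=Z_\eta$ and $E+2(n+1)\eta\le E_1$. Suppose that $\|YP_{E_1}\|\le\lambda$, that $0\le M\le1$, and that $\|P_{E_1}[Y,M]P_{E_1}\|\le\lambda\tau$. Then every unit vector $\Phi\in\operatorname{ran}P_E\otimes\mathbb C^d$ satisfies*
$$
\langle Y\Phi,MY\Phi\rangle\le\lambda^2\bigl(2\langle\Phi,M\Phi\rangle+2^{-n}+4\tau\bigr).
$$

*Proof.* Take $\lambda=1$. For $k\le n+1$ the vector $Y^k\Phi$ has energy at most $E_1$, so $a_k=\langle Y^k\Phi,MY^k\Phi\rangle\in[0,1]$. Commuting one factor $Y$ through $M$ and using the Cauchy–Schwarz inequality gives $a_k\le a_{k-1}+a_{k+1}/4+\tau$. Equivalently,
$$
a_k-2a_{k-1}\le\tfrac12(a_{k+1}-2a_k)+2\tau .
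$$
Iterate this from $k=1$ to $k=n$. ∎

The next lemma is a quantitative relative of Kadison's transitivity theorem.

**Lemma 4.2.** *Let $Y$ be defined on $\operatorname{ran}P_E$, and let $\tau\le1$. Suppose that for all unit vectors $\Phi\in\operatorname{ran}P_E\otimes\mathbb C^d$ and all $M$ outside $J$:*

1. $|\langle Y\Phi,M\Phi\rangle-\langle\Phi,MY\Phi\rangle|\le\lambda\tau$;
2. $\langle Y\Phi,MY\Phi\rangle\le\lambda^2(\langle\Phi,M\Phi\rangle+\tau)$ *whenever* $M\ge0$.

*Then there is a self-adjoint operator $k$ on $J$ with $\|k\|\le3\lambda$ and $\|(Y-k)P_E\|\le C\lambda\tau^{1/4}$.*

*Proof.* Take $\lambda=1$ and first fix $\Phi$. Regard $\Phi$ and $\Psi=Y\Phi$ as Hilbert–Schmidt operators from the conjugate of the Hilbert space of $J$ to the outside space. Condition 2 gives $\Psi\Psi^*\le\Phi\Phi^*+\Delta$, where $\Delta=(\Psi\Psi^*-\Phi\Phi^*)_+$ has trace at most $\tau$.

Douglas' lemma [Dou66] states that $AA^*\le BB^*$ implies $A=BD$ for a contraction $D$. Applied to the row $B=(\Phi,\Delta^{1/2})$, it provides a contraction $k_1$ on $J$ with $\|Y\Phi-k_1\Phi\|\le\sqrt\tau$.

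We next make this operator self-adjoint. Put $\Xi=(k_1^*-k_1)\Phi$. Condition 1 gives $|\langle\Phi,M\Xi\rangle|\le3\sqrt\tau$ for all $M$ outside $J$. The supremum of the left-hand side equals $\|\sqrt\sigma\sqrt{\sigma'}\|_1$, where $\sigma,\sigma'$ are the reduced density operators of $\Phi,\Xi$ on $J$.

Let $\Pi$ project onto the positive spectral subspace of $\sigma-\sigma'$. The inequality $\|\sqrt\sigma-\sqrt{\sigma'}\|_2^2\le\|\sigma-\sigma'\|_1$ of [PSt70] yields
$$
\|(1-\Pi)\Phi\|^2+\|\Pi\Xi\|^2\le\operatorname{tr}\sqrt\sigma\sqrt{\sigma'}\le3\sqrt\tau .
$$
Therefore $k=k_1\Pi+\Pi k_1^*-\frac12\Pi(k_1+k_1^*)\Pi$ satisfies $\|(Y-k)\Phi\|\le C\tau^{1/4}$.

Finally, $\|(Y-k)\Phi\|^2$ is linear in the density matrix that $\Phi$ induces on the finite-dimensional space $\operatorname{ran}P_E$, and every density matrix arises in this way. It is convex and weakly lower semicontinuous in $k$, which ranges over a weakly compact convex set. By the minimax theorem [Sio58], one $k$ serves for all $\Phi$. ∎

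Combining the two lemmas gives the following.

**Corollary 4.3.** *Let $E+2(n+1)\eta\le E_1$ and $\|Z_\eta P_{E_1}\|\le\lambda$, with $1\le\lambda\le n^C$. Suppose that $P_{E_1}[Z_\eta,M]P_{E_1}\approx0$ for all $M$ outside an interval $J'$. Then $Z_\eta P_E\approx kP_E$ for a self-adjoint $k$ on $J'$ with $\|k\|\le5\lambda$.*

We also need the Lieb–Robinson estimate for bounded couplings. Let $\mathcal A_y$ be the algebra of bounded operators on the sites $j>y$.

**Lemma 4.4.** *Let $\alpha_t$ be the Heisenberg evolution of a finite sum of bounded terms, which may depend continuously on time. Suppose that for each $z\in[y',y]$ the terms crossing the bond $(z,z+1)$ have diameter at most $r$ and total norm at most $\kappa$. Then, for $B\in\mathcal A_y$,*
$$
\operatorname{dist}(\alpha_t(B),\mathcal A_{y'})\le\|B\|\exp\bigl(15\kappa|t|-2(y-y')/r\bigr).
$$

*Proof.* Let $t\ge0$, and let $\varrho(z,t)\le1$ be the supremum of this distance over contractions in $\mathcal A_z$. For $y'\le z\le y$, compare with the evolution from which the terms crossing $(z,z+1)$ are omitted. Duhamel's formula gives $\varrho(z,t)\le2\kappa\int_0^t\varrho(z-r,s)\,ds$. Now apply Gronwall's inequality to $\sup_{z\le y}e^{2(z-y')/r}\varrho(z,t)$. ∎

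The mirror image of this statement holds as well. The two estimates can be combined by taking partial expectations in a fixed product state. This approximates $\alpha_t(B)$ by an operator on a finite interval, preserving self-adjointness and the norm bound.

### 4.2 A light cone

We write $J^R$ for the set of sites within distance $R$ of $J$. The next theorem is where the small parameter in (A2) enters. Its proof is given in the appendix.

**Theorem 4.5.** *Let $n$ be large, $R=n^{53}$ and $n^{-3}\le\eta\le1$. Let $Z$ be a form of size at most one on an interval $J$ with $|J|\le e^{\sqrt n}$. Then, for all $M$ outside $J^R$,*
$$
P_{3n}[Z_\eta,M]P_{3n}\approx0,\qquad P_{\eta/2}\,M(Z-Z_\eta)P_{\eta/2}\approx0 . \tag{4.2}
$$

Used directly, this theorem would give a velocity that is a large power of $\log\ell$, whereas Section 5 requires $o(\log\ell)$. We therefore use it at two different accuracies.

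**Theorem 4.6.** *Let $\ell$ be large, $n=\lceil(\log\ell)^2\rceil$, and let $\Omega$ be a normalised ground state. There is a constant $C$ such that, with $v=(\log n)^C$,*
$$
\operatorname{Im}\bigl\langle B\Omega,\,e^{-itK}\chi(4n^2K)A\Omega\bigr\rangle\approx0
$$
*whenever $|t|\le\ell$ and $A,B$ are self-adjoint contractions on two sites at distance at least $v|t|+n^C$.*

*Proof. Step 1: two approximations of the energy density.* Let $e_j$ be $h_j-\mu N_j-bX_j+w_j$ minus its expectation in $\Omega$, with $w_\ell=0$. These are forms of size at most $C$ on $\{j,j+1\}$. Filtering leaves $K$ unchanged, so $K=\sum_j(e_j)_1$.

Apply (4.1), (4.2) and Corollary 4.3 with $\eta=E=1$ and $E_1=3n$. We obtain self-adjoint operators $k_j^{(n)}$ on $\{j,j+1\}^{n^{53}}$ such that
$$
\|k_j^{(n)}\|\le Cn,\qquad \bigl\|\bigl((e_j)_1-k_j^{(n)}\bigr)P_1\bigr\|\le Ce^{-cn}.
$$
Do the same with $n$ replaced by $m=\lceil C_0\log n\rceil$, where $C_0$ will be fixed below. The difference $d_j=k_j^{(n)}-k_j^{(m)}$ is strictly local and has norm at most $Cn$. Moreover, $\|d_jP_1\|\le\lambda_0:=Ce^{-cm}$.

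*Step 2: reducing the norm of $d_j$.* Put $\eta=n^{-2}$ and $Y=(d_j^2)_\eta$. By (4.1), $\|YP_{1/2}\|\le C\lambda_0^2$. Let $M\ge0$ be outside the $n^{53}$-neighbourhood of the support of $d_j$, and let $\Phi\in\operatorname{ran}P_{\eta/2}\otimes\mathbb C^d$ be a unit vector. The second relation in (4.2) gives
$$
\langle d_j\Phi,Md_j\Phi\rangle=\langle\Phi,Md_j^2\Phi\rangle\approx\langle\Phi,MY\Phi\rangle .
$$
The first relation in (4.2) allows us to use Lemma 4.1 with $E_1=1/2$. With the Cauchy–Schwarz inequality it gives
$$
|\langle\Phi,MY\Phi\rangle|\le C\lambda_0^2\langle\Phi,M\Phi\rangle+Ce^{-cn}.
$$
Since $d_j$ commutes with all operators outside its support, Lemma 4.2 applies. It provides a self-adjoint $\hat d_j$ on this neighbourhood with $\|\hat d_j\|\le C\lambda_0$ and $d_jP_{\eta/2}\approx\hat d_jP_{\eta/2}$.

Set
$$
\hat K=K^{\rm s}+\sum_j\hat d_j,\qquad K^{\rm s}=\sum_jk_j^{(m)} .
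$$
As $\ell\le e^{\sqrt n}$, we have $KP_{\eta/2}\approx\hat KP_{\eta/2}$. Duhamel's formula then gives
$$
e^{-itK}P_{\eta/2}\approx e^{-it\hat K}P_{\eta/2}\qquad(|t|\le\ell). \tag{4.3}
$$

*Step 3: the velocity of $\hat K$.* We separate the two ranges in the interaction picture, as in [FGCG15]. Lemma 4.4 applies to $K^{\rm s}$ with $r=\kappa=m^C$. Let $R_0=Cn^{53}\ge nr$ bound the diameters of the $\hat d_j$, and put $t_0=R_0/(15\kappa r)$.

For $|t|\le t_0$ write $e^{-it\hat K}=e^{-itK^{\rm s}}U(t)$. The generator of $U$ is $\sum_je^{itK^{\rm s}}\hat d_je^{-itK^{\rm s}}$. By Lemma 4.4, each term is within $Ce^{-n}$ of a self-adjoint operator of diameter at most $3R_0$ and norm at most $C\lambda_0$. We make this replacement, which changes $U(t)$ by an error $\approx0$. We choose $C_0$ so large that $R_0\lambda_0t_0\le1$.

By Lemma 4.4, each of the two unitary factors now defines an automorphism $\alpha$ with
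$$
\operatorname{dist}(\alpha(D),\mathcal A_{y-3kR_0})\le Ce^{-2k}\|D\|\qquad(D\in\mathcal A_y,\ k\ge0).
$$
Hence $\alpha(D)=\sum_kD_k$, with $D_k\in\mathcal A_{y-3kR_0}$ and $\sum_ke^k\|D_k\|\le C\|D\|$. Bounds of this kind multiply under composition. For any $|t|\le\ell$, the evolution of a contraction in $\mathcal A_y$ is therefore within
$$
C^{2|t|/t_0+2}e^{-k}+Ce^{-cn}
$$
of $\mathcal A_{y-3kR_0}$. The same holds in the opposite direction. Up to an error $\approx0$, supports thus spread under $\hat K$ by at most $m^C|t|+CnR_0$.

*Step 4: conclusion.* By (4.2) and Corollary 4.3 there is a self-adjoint $\hat A$ with $\|\hat A\|\le C$, supported within distance $n^{53}$ of $A$, such that
$$
\hat A\Omega\approx A_{\eta/4}\Omega=\chi(4n^2K)A\Omega\in\operatorname{ran}P_{\eta/2}.
$$
By (4.3), the scalar product in the theorem is $\approx\langle\Omega,B\,e^{-it\hat K}\hat Ae^{it\hat K}\Omega\rangle$. The imaginary part of the latter is bounded by the norm of the commutator of the two self-adjoint factors. This is $\approx0$ by Step 3. ∎

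## 5 Absence of long-range order

### 5.1 General chains

We now assume that the chain is homogeneous and that $w_j$ conserves $N_j+N_{j+1}$. An *order parameter* is a family of translates $O_j$ of a one-site operator with two properties: $[N_j,O_j]=-qO_j$ for some $q\in\mathbb N$, and $O_j=\Pi O_j\Pi$ for a spectral projection $\Pi$ of $h_j$ of finite rank. We take
$$
X_j=O_j+O_j^*,\qquad Y_j=i(O_j^*-O_j).
$$
Sums over all sites are written without an index. Thus $i[N,X]=qY$ and $i[N,Y]=-qX$.

We assume admissibility uniformly in $\ell$ and locally uniformly in $(\mu,b)$. By Lemma 2.3 the ground-state energies satisfy
$$
|E_\ell(\mu,b)-\ell f(\mu,b)|\le C \tag{5.1}
$$
for a concave function $f$, which is even in $b$.

**Theorem 5.1.** *Let $\mu$ be regular for $f(\cdot,0)$. Then $\partial_bf(\mu,0)=0$. Moreover, $\ell^{-2}\langle O^*O\rangle\to0$ as $\ell\to\infty$ for every sequence of states whose energies at $(\mu,0)$ exceed $E_\ell(\mu,0)$ by a bounded amount.*

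*Proof. Step 1: choice of parameters.* Suppose that $a:=-\partial_b^+f(\mu,0)>0$, and choose a supergradient $(-\rho,-a)$ of $f$ at $(\mu,0)$. There are $C_1>0$ and arbitrarily small $\delta$ for which the second difference in Definition 2.1 is at most $C_1\delta^2$. For $|s|\le\delta$, concavity gives
$$
f(\mu+s,0)\ge f(\mu,0)-\rho s-C_1\delta^2,\qquad f(\mu+s,b)\le f(\mu,0)-\rho s-ab .
$$
Put $b=2C_1\delta^2/a$ and $\ell=\lceil\delta^{-3}\rceil$. By (5.1), every ground state at $(\mu+s,b)$ satisfies
$$
b\langle X\rangle\ge E_\ell(\mu+s,0)-E_\ell(\mu+s,b)\ge ab\ell/3 . \tag{5.2}
$$
The field changes energies by at most $Cb\ell$. Hence
$$
2E_\ell(\mu,b)-E_\ell(\mu+\delta,b)-E_\ell(\mu-\delta,b)\le C\ell\delta^2 .
$$
Consequently there is an $s$ with $|s|\le\delta/2$ such that $E_\ell(\cdot,b)$ has a second-order expansion at $\mu+s$, with $-\part_\mu^2E_\ell\le C\ell$. We fix these parameters and a ground state $\Omega$.

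*Step 2: the uniform mode.* Let $\nu$ be the spectral measure of $K$ in the vector $Y\Omega$. Only the field breaks the symmetry generated by $N$. Differentiating the form along this symmetry gives
$$
i\omega\langle\psi,N\Omega\rangle=qb\,\langle\psi,Y\Omega\rangle\qquad\text{if }K\psi=\omega\psi .
$$
Thus $\nu(\{0\})=0$. Since $q\langle X\rangle=2\operatorname{Im}\langle N\Omega,Y\Omega\rangle$, we also get $\langle X\rangle=2b\int\omega^{-1}d\nu$.

The trial states of second-order perturbation theory give
$$
q^2b^2\int\omega^{-3}d\nu\le-\tfrac12\partial_\mu^2E_\ell .
$$
Further, $\int\omega\,d\nu=\frac12\langle[Y,[K,Y]]\rangle$ in the sense of forms. This is a sum of $O(\ell)$ local terms, each bounded by (A2) and (A3). Altogether,
$$
\int\omega^{-1}d\nu\ge c\ell\delta^{-2},\qquad\int\omega^{-3}d\nu\le C\ell\delta^{-4},\qquad\int\omega\,d\nu\le C\ell .
$$
The last two bounds show that, for suitable constants, the complement of $[c\delta,C\delta]$ contributes at most half of the lower bound for the first integral. Therefore
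$$
\nu([c\delta,C\delta])\ge c\,\ell/\delta . \tag{5.3}
$$

*Step 3: fluctuations at every scale.* For $x>0$ the function
$$
\varphi(x)=\int_0^1(1-t)\sin(tx)\,dt=\frac{x-\sin x}{x^2}
$$
is comparable to $\min(x,1/x)$. For $\delta^{-1/2}\le\tau\le\delta^{-1}$ define the positive semi-definite matrix
$$
S^\tau_{jk}=\operatorname{Re}\bigl\langle Y_j\Omega,\varphi(\tau K)\chi(4n^2K)Y_k\Omega\bigr\rangle ,
$$
with $n$ as in Theorem 4.6. By (5.3), $\sum_{j,k}S^\tau_{jk}\ge c\tau\ell$.

Theorem 4.6 shows that $S^\tau_{jk}\approx0$ for $|j-k|\ge2v\tau$. For the other entries we use $2S^\tau_{jk}\le S^\tau_{jj}+S^\tau_{kk}$. It follows that
$$
\sum_jS^\tau_{jj}\ge c\,\ell/v .
$$
Now sum over those $\tau$ that are powers of two. There are at least $c\log\ell$ of them, whereas $\sum_\tau\varphi(\tau\omega)\le C$ for all $\omega\ge0$. Hence
$$
c\,\ell\,\frac{\log\ell}{v}\le C\sum_j\|Y_j\|^2\le C\ell .
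$$
Since $v\le(\log\log\ell)^C$, this is impossible for small $\delta$. Thus $a=0$.

*Step 4: long-range order.* We use a variant of the trial states in [KHL89]. Let $\Gamma$ be one of the given states, and put $\bar X=X/(\ell\|X_1\|)$ and $F_\pm=\cos(\bar X/2\mp\pi/4)$. In the state
$$
\Gamma'=F_+\Gamma F_++e^{i\pi N/q}F_-\Gamma F_-e^{-i\pi N/q}
$$
the expectation of $\bar X$ is $\langle\bar X\sin\bar X\rangle_\Gamma\ge c\langle\bar X^2\rangle_\Gamma$.

At $b=0$, the energy of $\Gamma'$ is the mean of the energies of $e^{\pm i\bar X/2}\Gamma e^{\mp i\bar X/2}$. These unitaries are products of one-site factors $U_j$ with $\|h_j^{1/2}(U_j-1)h_j^{-1/2}\|\le C/\ell$. As $\langle h_j\rangle_\Gamma\le C$, they change the energy by at most $C$. Hence
$$
E_\ell(\mu,b)\le E_\ell(\mu,0)+C-cb\ell\langle\bar X^2\rangle_\Gamma .
$$
Letting $\ell\to\infty$ and then $b\to0+$ gives $\ell^{-2}\langle X^2\rangle\to0$. By symmetry the same holds for $Y$, and $2O^*O\le X^2+Y^2$. ∎

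**Corollary 5.2.** *Let $H$ be a translation-invariant spin chain Hamiltonian of finite range, with finite-dimensional sites, whose terms conserve an integer charge $N=\sum_jN_j$. For every regular $\mu$, and so for almost every $\mu$, all periodic states that minimise the energy density of $H-\mu N$ are invariant under the symmetry generated by $N$.*

*Proof.* Suppose that a local operator of non-zero charge has a non-zero expectation in such a state. Group the sites into blocks that contain this operator and whose length is a multiple of the period exceeding the range. After a shift of $N_j$, the blocked chain is admissible with $h_j=1$. Adjusting the phase of the operator and using the state as a trial state gives $\partial_b^+f(\mu,0)<0$. This contradicts Theorem 5.1. ∎

### 5.2 The Bose gas

**Theorem 5.3.** *Suppose that the gas of Section 2.1 has finite compressibility at $\rho>0$. Then its ground states satisfy*
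$$
\lim_{k\to0+}\ \limsup_{\substack{L\to\infty\\ N/L\to\rho}}\ \frac1N\sum_{|p|\le k}\mathcal N(p)=0 .
$$
*In particular, the largest eigenvalue of the one-particle density matrix is $o(N)$. For almost every $\mu$ this holds at every $\rho>0$ that minimises $e(\rho)-\mu\rho$.*

*Proof.* Consider the chain of Theorem 3.2 with $\ell$ sites. Let $\zeta$ be supported in $[11,10\ell+9]$ and equal to one on $[12,10\ell+8]$. Localising the ground state of a large circle with $\zeta$ gives a state $\Gamma_{\ell,L}$ of the chain. For any $\rho$ and $\mu$, translation invariance and (2.1) bound its energy at $b=0$ by
$$
10\ell\,(e(\rho)-\mu\rho)+C \tag{5.4}
$$
once $L$ is large. Here $C$ depends on $\rho$ and $\mu$ but not on $\ell$.

Conversely, copies of a ground state of the chain, placed with period $10\ell+4$, do not interact. Therefore $E_\ell(\mu,0)\ge(10\ell+4)f(\mu)$. Together with (5.4) this shows that $f(\mu,0)=10f(\mu)$.

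Now let $\mu$ be a regular point associated with $\rho$. By (5.1) and (5.4), the states $\Gamma_{\ell,L}$ have bounded excess energy. In particular, $\langle h_j\rangle\le C$ in these states.

Take $\phi\ge0$ smooth, supported in $[3,7]$, with integral one. Let $a_j$ be the annihilation operator of $\phi(\cdot-10j)$, and put $a=\sum_ja_j$. The Fourier transform of $\sum_j\phi(\cdot-10j)$ has modulus at least $\ell/2$ for $|p|\le1/(10\ell)$. Hence
$$
\frac1L\sum_{|p|\le1/(10\ell)}\mathcal N(p)\le\frac4{\ell^2}\langle a^*a\rangle_{\Gamma_{\ell,L}} . \tag{5.5}
$$

By (A1), $a_jh_j^{-1/4}$ is bounded, so $a_jh_j^{-1/2}$ is compact. Given $\varepsilon>0$, we can therefore choose an order parameter $O_j=\Pi a_j\Pi$ with $\|(a_j-O_j)h_j^{-1/2}\|\le\varepsilon$. Then
$$
\ell^{-2}\langle a^*a\rangle\le2\ell^{-2}\langle O^*O\rangle+C\varepsilon^2 .
$$
In (5.5) let first $L\to\infty$, then $\ell\to\infty$ using Theorem 5.1, and finally $\varepsilon\to0$. ∎

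**Remark 5.4.** The exceptional set in Corollary 5.2 need not be empty: for the isotropic Heisenberg ferromagnet it contains $\mu=0$. We do not decide whether a Bose gas in our class can condense at a density where its compressibility is infinite. Nor does the argument give the power law predicted in [Hal81].

## Appendix A. A decoupling theorem

Here we prove Theorem 4.5. The bound (A2) is only useful where the particle number is controlled. We call a site *tame* if $N_j^4\le C(h_j+n^8)$. We first treat chains that are tame near $J$, and then remove this condition. Throughout,
$$
\varepsilon=n^{-5},\qquad\Lambda=n^{40},\qquad\beta=\Lambda/(10n).
$$
Since $\varepsilon^{-1}x^{3/4}\le\varepsilon x+\varepsilon^{-7}$, a coupling between tame sites obeys
$$
\pm w_j\le C\varepsilon(h_j+h_{j+1}+\Lambda)\le C\varepsilon(K_I+\Lambda)\qquad(j,j+1\in I). \tag{A.1}
$$

**Lemma A.1.** *Let $Z$ be a form of size at most one on an interval $J$ of any length. Suppose that the sites within distance $n$ of the end points of $J$ are tame. Then, for $M$ outside $J^n$,*
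$$
P_\Lambda[Z_\beta,M]P_\Lambda\approx0,\qquad P_1M(Z-Z_\beta)P_1\approx0 .
$$

*Proof.* We introduce decoupling parameters, as in the cluster expansion of [GJS74]. For $J=[x,y]$ put $W_i=w_{x-i}+w_{y+i-1}$, omitting couplings that do not exist, and
$$
K(s)=K-\sum_{i=1}^n(1-s_i)W_i,\qquad s\in[0,1]^n .
$$
By (A.1), the form $K(s)+\Lambda$ is uniformly comparable to $K+\Lambda$. Let $Z^s_\beta$ be $Z$ filtered with $K(s)$, and define
$$
\Theta_1(s)=\chi\Bigl(\frac{K(s)}\Lambda\Bigr)[Z^s_\beta,M]\,\chi\Bigl(\frac{K(s)}\Lambda\Bigr),\qquad
\Theta_2(s)=\chi\Bigl(\frac{4K(s)}\beta\Bigr)M(Z-Z^s_\beta)\,\chi\Bigl(\frac{4K(s)}\beta\Bigr).
$$

Both expressions vanish if some $s_i=0$. Indeed, in that case $K(s)=K_{\rm in}+K_{\rm out}$, where $K_{\rm in}$ acts on $J^{i-1}$ and $K_{\rm out}$ on its complement. So $Z^s_\beta$ acts on $J^{i-1}$, and $\Theta_1=0$. By Lemma 2.3 and (A.1), both summands can be taken to be bounded below by $-Cn\varepsilon\Lambda$. The cut-offs in $\Theta_2$ then confine $K_{\rm in}$, which commutes with $M$, to an interval of length less than $\beta$. The filter has no effect on this interval, and so $\Theta_2=0$. It follows that
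$$
\Theta_a(1,\dots,1)=\int_{[0,1]^n}\partial_{s_1}\cdots\partial_{s_n}\Theta_a(s)\,ds\qquad(a=1,2). \tag{A.2}
$$

To estimate the derivative, put $G=(K/\Lambda+1)^{1/2}$. For $|z|\le10$,
$$
\|G(K(s)/\Lambda-z)^{-1}G\|\le C|\operatorname{Im}z|^{-1},\qquad\|G^{-1}(W_i/\Lambda)G^{-1}\|\le C\varepsilon .
$$
A derivative $\partial_S$ of the resolvent in $k$ distinct variables is a sum of $k!$ products. Each contains $k+1$ resolvents and $k$ factors $W_i/\Lambda$.

For $F$ supported in $[-8,8]$ we use the Helffer–Sjöstrand formula [Dav95], with an almost analytic extension that satisfies $|\bar\partial\tilde F(z)|\le C^{k+1}\|F\|_{C^{k+2}}|\operatorname{Im}z|^{k+1}$. This gives
$$
\|G\,\partial_SF(K(s)/\Lambda)\,G\|\le C(C\varepsilon n)^k\|F\|_{C^{k+2}} . \tag{A.3}
$$

Because $Z^s_\beta$ changes the energy by at most $2\beta$, we may insert $\chi(K(s)/(4\Lambda))$ between $Z^s_\beta$ and $M$. Each $\Theta_a$ then consists of two integrals against $\check\chi(t)\,dt$. The integrands are products of $Z$, $M$ and at most three operators $F(K(s)/\Lambda)$, where
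$$
\|F\|_{C^k}\le\bigl(Cn(n^2+|t|)\bigr)^k\qquad(k\le n+2).
$$
We also have $\|G^{-1}ZG^{-1}\|+\|G^{-1}MZG^{-1}\|\le C\Lambda$. By the Leibniz rule, (A.3) and the decay of $\check\chi$, the integrand in (A.2) is bounded by
$$
\Lambda\,(C\varepsilon n)^n(Cn^3)^{n+7}\le n^{61}(C/n)^n\approx0 . \qquad ∎
$$

**Lemma A.2.** *Under the assumptions of Theorem 4.5, suppose that all sites of $J^{3R}$ are tame. Then*
$$
P_\beta[Z_\eta,M]P_\beta\approx0,\qquad P_\eta M(Z-Z_\eta)P_\eta\approx0 .
$$

*Proof.* Write $K=\sum_je_j$ as in the proof of Theorem 4.6. Combine the terms to the left of $J^{2R}$ into one form, and likewise those to the right. By Lemma 2.3, all resulting pieces have size at most $C$.

Apply Lemma A.1 and Corollary 4.3, with filter width $\beta$, $E=3\beta$ and $E_1=\Lambda$, to each piece and to $Z$. We obtain self-adjoint representatives of norm at most $C\Lambda$, with supports enlarged by $n$. If $\hat K$ is the sum of those for the pieces and $\hat Z$ is the one for $Z$, then
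$$
KP_{3\beta}\approx\hat KP_{3\beta},\qquad Z_\beta P_{3\beta}\approx\hat ZP_{3\beta}.
$$
For $|t|\le n^{10}$ this implies
$$
e^{itK}Z_\beta e^{-itK}P_\beta\approx e^{it\hat K}\hat Ze^{-it\hat K}P_\beta .
$$
The two long pieces do not meet $J^{R+1}$. Lemma 4.4 therefore applies with $r=2n+2$ and $\kappa=Cn\Lambda$, and its exponent is at most $Cn^{51}-cn^{52}$. Hence
$$
P_\beta[e^{itK}Z_\beta e^{-itK},M]P_\beta\approx0\qquad(|t|\le n^{10}). \tag{A.4}
$$
Integrating against $\eta\check\chi(\eta t)$ proves the first claim, since the times $|t|>n^{10}$ contribute $\approx0$.

For the second claim, Lemma A.1 allows us to replace $Z$ by $Z_\beta$. Let $Z_+$ be obtained from $Z_\beta$ with the multiplier
$$
\mathbf 1_{\{\omega>0\}}\bigl(1-\chi(\omega/\eta)\bigr)\chi\bigl(\omega/(2\beta)\bigr)
$$
in the energy transfer $\omega$. Since $K\ge0$, we have $(Z_\beta-Z_\eta)P_\eta=Z_+P_\eta$ and $P_\eta Z_+=0$. Thus
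$$
P_\eta M(Z_\beta-Z_\eta)P_\eta=P_\eta[M,Z_+]P_\eta .
$$
The Fourier transform of the multiplier is bounded by $C\beta e^{-c\sqrt{\eta|t|}}$, so the right-hand side is $\approx0$ by (A.4). ∎

**Lemma A.3.** *In every admissible chain, $\|e^{cN_j}P_E\|\le Ce^{C\sqrt E}$ for $E\ge1$.*

*Proof.* This is a Combes–Thomas estimate. By (A1) and (A3), $K\ge c_0N_j^2-1$. With $\pi=\mathbf 1(c_0N_j^2\le5E)$ we therefore have $\tilde K:=K+5E\pi\ge4E$.

Let $\theta=\exp(c\min(N_j,k))$. Only $w_{j-1}$, $w_j$ and $X_j$ fail to commute with $\theta$. Decompose them according to the change in $N_j$. The finitely many components are averages of conjugates by $e^{itN_j}$, and so obey the same form bounds. Hence $\theta\tilde K\theta^{-1}-\tilde K$ has form bound $O(c)$ relative to $\tilde K$. For small $c$ this gives $\|\theta\tilde K^{-1}\theta^{-1}\|\le1/(2E)$.

From $P_E=\tilde K^{-1}(P_EK+5E\pi P_E)$ we obtain
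$$
\|\theta P_E\|\le\tfrac12\|\theta P_E\|+\tfrac52\|\theta\pi\| .
$$
Now let $k\to\infty$. ∎

*Proof of Theorem 4.5.* For $j\in J^{3R}$ replace $h_j$ by $h_j+U_j$, where $U_j=(N_j-n^2)_+^4$. These sites become tame.

Lemma A.3, applied to each subchain, shows that every $E_I$ increases by at most $Ce^{-cn^2}$. The modified chain is therefore admissible with comparable constants, and $Z$ has size at most $C$ in it. We denote its operators by primes.

Put $P=P_{24n}$ and $P'=P'_{24n}$. Lemma A.3, applied to both chains, shows that the ranges of $P$ and $P'$ lie in both operator domains, and that
$$
(K-K')P\approx0,\qquad(K-K')P'\approx0 .
$$

Consider $F(\omega)=e^{it\omega}\chi(\omega/E)$ with $n^{-4}\le E\le12n$ and $|t|\le n^{10}$. Fourier transformation and Duhamel's formula give $F(K)P\approx F(K')P$ and $P'F(K)\approx P'F(K')$. Since $F(K)=F(K)P$ and $F(K')=P'F(K')$, both operators are $\approx P'F(K')P$. Repeating the argument for $(\omega+1)F(\omega)$ yields
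$$
(K+1)\bigl(F(K)-F(K')\bigr)\approx0 . \tag{A.5}
$$

Finally, consider
$$
\chi\bigl(K/(3n)\bigr)[Z_\eta,M]\,\chi\bigl(K/(3n)\bigr)\qquad\text{and}\qquad\chi(2K/\eta)\,M(Z-Z_\eta)\,\chi(2K/\eta),
$$
and insert $\chi(K/(12n))$ between $Z_\eta$ and $M$. Up to errors $\approx0$, these expressions are integrals of products of $Z$, $M$ and operators $F(K)$ of the above type. By (A.5) they are $\approx$ their primed counterparts, which are $\approx0$ by Lemma A.2. Multiplying on both sides by $P_{3n}$ and $P_{\eta/2}$, respectively, gives (4.2). ∎
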